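# The multidimensional polynomial Szemerédi theorem in the primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every subset of $\mathbb P^d$ of positive relative density contains every polynomial configuration $x+P_1(y),\dots,x+P_k(y)$, where $P_j\in\mathbb Z[y]^d$ and $P_j(0)=0$. No general position hypothesis is needed, one may take $1\le y\le N^{\varepsilon}$, and we obtain the correct order of magnitude for the number of configurations. This confirms a conjecture of Lott, Magyar, Petridis and Pintz.

## 1. Introduction

Let $\mathbb P$ be the set of primes, $[N]=\mathbb Z\cap[1,N]$ and $\mathbb P_N=\mathbb P\cap[N]$. Bergelson and Leibman [BL] proved that dense subsets of $\mathbb Z^d$ contain every polynomial configuration with zero constant terms. For relatively dense subsets of $\mathbb P^d$, the following cases were known.

* **Dimension one.** Green and Tao [GT1] treated linear configurations. Tao and Ziegler treated polynomial ones, first with $y\le N^\varepsilon$ [TZ1] and then with $y$ polylogarithmic [TZ2].
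* **Linear configurations in any dimension.** These are due to Cook, Magyar and Titichetrakun [CMT] and to Tao and Ziegler [TZ3]. Fox and Zhao [FZ] gave a short proof.
* **Configurations in general position.** Lott, Magyar, Petridis and Pintz [LMPP] treated $P_j=p_j(y)v_j$, with $y$ polylogarithmic, when every coordinate of each difference $P_j-P_{j'}$ has the full degree of that difference.

The last hypothesis excludes, for example, the polynomial corner
$$(x_1,x_2),\quad (x_1+y,x_2),\quad (x_1,x_2+y^2).$$

Fox and Zhao observed that the general statement would follow from conjectures of Bateman–Horn type. In [LMPP, "Further directions"] it is conjectured, at least without a bound on $y$. The authors indicate how [MTW] should give certain cases of equal degree. They note that extending this approach to unequal degrees, or to small $y$, would need cases of the Bateman–Horn conjecture that are out of reach.

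We prove the general statement unconditionally.

**Theorem 1.** *Let $k\ge2$, and let $P_1,\dots,P_k\in\mathbb Z[y]^d$ be distinct, of degree at most $D$, with $P_j(0)=0$. Write $P_{j,i}$ for the $i$-th coordinate of $P_j$, and put*
$$\kappa=\sum_{i=1}^d\big|\{P_{1,i},\dots,P_{k,i}\}\big|.$$
*For $\delta>0$ and $0<\varepsilon\le 1/D$ there are $c>0$ and $N_0$ such that the following holds. If $N\ge N_0$, $N^\varepsilon\le M\le N^{1/D}$, and $A\subseteq\mathbb P_N^d$ has $|A|\ge\delta|\mathbb P_N|^d$, then*
$$\#\{(x,y)\in\mathbb Z^d\times[M]:\ x+P_j(y)\in A\text{ for all }j\}\ \ge\ c\,\frac{N^dM}{(\log N)^{\kappa}}.$$

In particular, every subset of $\mathbb P^d$ of positive upper relative density contains infinitely many such configurations with distinct points. A standard upper bound sieve shows that the bound is sharp up to the value of $c$. We do not obtain the polylogarithmic range for $y$ that is known in general position, and we give no explicit value of $c$.

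### The method

The sampling argument of [FZ] needs a weight that is pseudorandom along many polynomial forms. The number of forms depends on the density of $A$ relative to the weight. For the usual sieve weights this is circular: more forms require a lower sieve level, which lowers the density. This is why [FZ] and [TZ3] use the primes themselves as the weight.

We break the circle with the idea of Dodos and Kanellopoulos [DK], which develops ideas of Conlon–Fox–Zhao and Tao–Ziegler. Under a majorant satisfying a single norm condition, the Gowers norm of a function can be tested by correlations that are *linear* in that function.

Our weight is a product $\nu=\rho\tau$. Here $\rho$ is a sieve of very low level, and $\tau$ is a bounded sieve whose level does not depend on the number of forms. The density of the primes relative to $\nu$ is governed by the higher level. We cannot evaluate long correlations of $\nu$ by expanding divisor sums, but a linear test contains only one copy of $\nu$. Moreover, the norm condition on $\rho$ passes to almost all short progressions by Markov's inequality. Hence $\nu-\rho$ is locally Gowers uniform of the required order (Section 4). A weighted PET induction (Section 5) then supplies what the sampling argument needs (Section 6).

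## 2. Quoted results

We use the standard Gowers norms on $\mathbb Z_{H'}=\mathbb Z/H'\mathbb Z$. For $H'>2H$, put
$$\|f\|_{U^s[H]}=\|f1_{[H]}\|_{U^s(\mathbb Z_{H'})}\big/\|1_{[H]}\|_{U^s(\mathbb Z_{H'})}.$$

**Theorem A** ([BL], in its usual finitary form). *Let $p_1,\dots,p_k\in\mathbb Z[t]^m$ vanish at $0$, and let $\delta'>0$. There is $J$ such that every $E\subseteq[J]^m$ with $|E|\ge\delta'J^m$ contains $u,u+p_1(t),\dots,u+p_k(t)$ for some $u$ and some $t\in[J]$.*

Fix a nilmanifold $G/\Gamma$, with $G$ connected and simply connected, a smooth Riemannian metric on it, and a Lipschitz bound. The associated *class of nilsequences* consists of all $\psi(n)=F(g^nx)$, where $g\in G$, $x\in G/\Gamma$, and $F:G/\Gamma\to[-1,1]$ obeys that bound. A class is closed under $\psi(n)\mapsto\psi(a+qn)$ for $a,q\in\mathbb Z$.

The next theorem is deduced in [DK] from the equivalence of weak and strong uniformity norms and the inverse theorem of [GTZ].

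**Theorem B** ([DK, Theorem 5.1]). *For $s\ge2$ and $0<\gamma\le1$ there are $\gamma',c>0$ and a class $\Psi$ with the following property. Let $H'\in[20H,40H]$ be prime, and let $\tilde\rho:\mathbb Z_{H'}\to[0,\infty)$ satisfy $\|\tilde\rho-1\|_{U^{2s}(\mathbb Z_{H'})}\le\gamma'$. If $f:[H]\to\mathbb R$ has $|f|\le\tilde\rho$ and $\|f\|_{U^s[H]}\ge\gamma$, then $|\mathbb E_{n\in[H]}f(n)\psi(n)|\ge c$ for some $\psi\in\Psi$.*

The last result uses the terminology of [GT2]. A sequence on $[H]$ in a nilmanifold is $\gamma$-equidistributed if the average of every Lipschitz $F$ along it is within $\gamma\|F\|_{\rm Lip}$ of $\int F$. It is *totally* $\gamma$-equidistributed if this holds on every progression of length at least $\gamma H$.

**Theorem C** (Green–Tao).

(i) *Fix a class $\Psi$ and $E\ge1$. There is $C_E$ such that for $\psi\in\Psi$, $H\ge1$ and $T\ge C_E$ one can find:*

* *a number $K\in[T,T^{C_E}]$ and a positive integer $q\le K$;*
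* *for each $j$ mod $q$, a filtered nilmanifold $G_j/\Gamma_j$ of dimension and degree $O(1)$, with a $K^{O(1)}$-rational Mal'cev basis;*
* *polynomial sequences $g_j$ such that $(g_j(n)\Gamma_j)_{n\in[H]}$ is totally $K^{-E}$-equidistributed.*

*These have the following property. If $I\subseteq[H]\cap(j+q\mathbb Z)$ has diameter at most $H/K^2$, then*
$$\psi(n)=F_I(g_j(n)\Gamma_j)+O(1/K)\qquad(n\in I),$$
*where $|F_I|\le1$ and $\|F_I\|_{\rm Lip}\le K^{O(1)}$. The implied constants depend only on $\Psi$, and not on $E$.*

(ii) *Let $g$ be a polynomial sequence on such a nilmanifold whose orbit on $[H_1]$ is not $K^{-O(1)}$-equidistributed. Then there is a horizontal character $\xi$, with $0<|\xi|\le K^{O(1)}$, such that $\xi(g(n))=\sum_i a_i\binom ni$ with $\|a_i\|_{\mathbb R/\mathbb Z}\le K^{O(1)}H_1^{-i}$ for $i\ge1$.*

Part (i) is the factorization theorem [GT2, Theorem 1.19], in the form derived in [GT3, §2]; see in particular the Claim there. Part (ii) is [GT2, Theorem 2.9].

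## 3. The weights

Throughout, $N\to\infty$. Let $w\to\infty$ with $w\le\log\log\log N$, and let $W=\prod_{p\le w}p$. Let $b\in\mathbb Z^d$ have all coordinates coprime to $W$. Unless stated otherwise, $x$ is averaged over
$$X=\{x\in[N]^d:x\equiv b\pmod W\}.$$
Put
$$B=\Big\lceil\exp\frac{\log N}{\sqrt{\log\log N}}\Big\rceil,\quad z=N^\eta,\quad R=N^{\varepsilon/20},\quad L=\lfloor N^{\varepsilon/2}\rfloor,\quad Y=\lfloor M/W^2\rfloor .$$
The constant $0<\eta<\varepsilon/20$ will be chosen in Section 6. Implied constants may depend on all fixed data, including $\eta$, unless stated otherwise. Note that $B=N^{o(1)}$.

Fix a smooth real function $\chi$ supported in $[-1,1]$ with $\chi(0)=1$, and let $c_\chi=\int_0^\infty\chi'(t)^2dt$. The low-level sieve is
$$\rho(n)=\frac{\varphi(W)\log z}{Wc_\chi}\Big(\sum_{e\mid n}\mu(e)\chi\Big(\frac{\log e}{\log z}\Big)\Big)^2 .$$

Let $\Pi=\prod_{z<p\le R}p$ and $\Sigma=\sum_{e\mid\Pi,\,e\le R}1/\varphi(e)$. Selberg's sieve provides real numbers $\lambda_e$, supported on $e\mid\Pi$ with $e\le R$, such that
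$$\lambda_1=1,\qquad|\lambda_e|\le1,\qquad\sum_{e,e'}\frac{\lambda_e\lambda_{e'}}{[e,e']}=\frac1\Sigma.$$
Define
$$\tau(n)=\Sigma\cdot\Big(\sum_{e\mid n}\lambda_e\Big)^2,\qquad \nu=\rho\tau,\qquad\theta=\nu-\rho=\rho(\tau-1).$$

We have $\Sigma\le\prod_{z<p\le R}(1-1/p)^{-1}$, and
$$\Sigma\prod_{p\le z}(1-1/p)^{-1}\ge\sum_{e\le R}\frac{\mu^2(e)}{\varphi(e)}\ge\log R.$$
Thus $\Sigma\asymp\log R/\log z$ by Mertens' theorem. Consequently $\nu$ takes the same value $\Theta$ at all primes $p>R$, and
$$\Theta\asymp\frac{\varphi(W)}W\log R,\qquad\textit{with constants independent of }\eta. \tag{1}$$

A nonzero integer of size $N^{O(1)}$ has $O(1/\eta)$ prime factors above $z$. Together with the divisor bound, this gives
$$\tau(n)=O(1),\qquad|\theta(n)|\ll\rho(n)\le B^{o(1)}\qquad(0<|n|\le N^{O(1)}). \tag{2}$$

The following estimate is standard; compare [TZ1, TZ2]. We include a proof to cover our ranges of parameters.

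**Lemma 2.** *Let $Q_1,\dots,Q_r\in\mathbb Z[\mathbf u]$ be fixed distinct polynomials with zero constant term, and suppose $\eta\le1/(8r)$. Let each variable $u$ range over $W\cdot I_u$, where $I_u\subseteq[-N,N]$ is an interval of at least $B$ integers. Let $n$ range over a reduced class mod $W$ in a subinterval of $[-2N,2N]$ of length at least $N^{1/2}$. Then, for each fixed $\ell\ge1$,*
$$\mathbb E_{\mathbf u}\Big|\mathbb E_n\prod_{j=1}^r\rho(n+Q_j(\mathbf u))-1\Big|^\ell=o(1).$$

*Proof.* Let $\Delta=\prod_{j<j'}(Q_j-Q_{j'})$. The event $\Delta(\mathbf u)=0$ has probability $O(1/B)$, so it is negligible by (2). Fix any other $\mathbf u$, and put
$$h_j=Q_j(\mathbf u)\in W\mathbb Z,\qquad\sigma=\sum_{p>w,\ p\mid\Delta(\mathbf u)}\frac1p.$$

Write $\chi(t)=\int\beta(\xi)e^{-(1+i\xi)t}d\xi$ with $\beta$ rapidly decreasing. Set $s_j=(1+i\xi_j)/\log z$, and define $s_j'$ similarly. Expand the divisor sums and use the Chinese remainder theorem. Up to an error $z^{2r}N^{-1/2+o(1)}$, the average over $n$ equals
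$$\Big(\frac{\varphi(W)\log z}{Wc_\chi}\Big)^r\int\prod_{p>w}E_p\ \prod_j\beta(\xi_j)\beta(\xi_j')\,d\xi_j\,d\xi_j',$$
where
$$E_p=\mathbb E_{n\bmod p}\prod_j(1-p^{-s_j}1_{p\mid n+h_j})(1-p^{-s_j'}1_{p\mid n+h_j}).$$
Compare $E_p$ with
$$E_p'=\prod_j\frac{(1-p^{-1-s_j})(1-p^{-1-s_j'})}{1-p^{-1-s_j-s_j'}}.$$
The ratio is $1+O(p^{-2})$ if $p\nmid\Delta(\mathbf u)$, and $1+O(1/p)$ in all cases. Hence the product of the ratios is $\exp(O(\sigma+1/w))$.

Suppose that all $|\xi_j|,|\xi_j'|\le\sqrt{\log z}$. Then the asymptotic $\zeta(1+s)\sim1/s$ gives
$$\prod_{p>w}E_p'=(1+o(1))\Big(\frac W{\varphi(W)\log z}\Big)^r\prod_j\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'}.$$
Elsewhere this product is at most $(\log z)^{O(1)}$ in magnitude, which the decay of $\beta$ absorbs. Also
$$\iint\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\beta(\xi)\beta(\xi')\,d\xi\,d\xi'=c_\chi.$$
So the average over $n$ is $1+o(1)+O(e^{O(\sigma)}-1)$.

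It remains to show that $e^{C\sigma}-1$ has mean $o(1)$ for each fixed $C$. Let $p_0=\log N/\log\log N$. Primes in $(p_0,\log N]$ contribute $o(1)$ to $\sigma$ by Mertens' theorem. Larger primes also contribute $o(1)$, since only $O(p_0)$ of them divide $\Delta(\mathbf u)$.

The product of the primes in $(w,p_0]$ is $B^{o(1)}$. Hence $\mathbf u$ is equidistributed modulo this product, up to a factor $1+o(1)$. Since $\Delta$ vanishes at a proportion $O(1/p)$ of the points mod $p$, the mean of $e^{C\sigma}$ is at most
$$(1+o(1))\prod_{p>w}(1+O(p^{-2}))=1+o(1).\qquad\square$$

Let $\mathcal Q_1,\dots,\mathcal Q_d$ be sets of such polynomials, and let $\eta$ be small in terms of their sizes. Lemma 2 and Hölder's inequality give
$$\mathbb E_{x,\mathbf u}\prod_{i=1}^d\prod_{Q\in\mathcal Q_i}\rho(x_i+Q(\mathbf u))=1+o(1). \tag{3}$$
This also holds if $x\equiv b \pmod W$ ranges over any box in $[-2N,2N]^d$ with sides at least $N^{1/2}$.

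## 4. Local Gowers uniformity of $\theta$

We begin with a Type I estimate in the spirit of [GT3, §3] and [Mat]. The important point is that the exponent $1/5$ does not depend on the class.

**Lemma 3.** *For each class $\Psi$ there is $C$ with the following property. If $\psi\in\Psi$, $T\ge C$ and $H\ge T^C$, then all but at most $T^C$ primes $p\le H^{1/5}$ satisfy*
$$\max_r\Big|\sum_{n\in[H]}\Big(1_{n\equiv r\ (p)}-\frac1p\Big)\psi(n)\Big|\le\frac{CH}{pT}. \tag{4}$$

*Proof.* Apply Theorem C(i) with a large constant $E$. The exponents $O(1)$ below do not depend on $E$. By choosing $C$ last, we may assume that $H$ exceeds any required fixed power of $K$.

Partition $[H]$ into progressions $I$ of step $q$, diameter at most $H/K^2$, and size at least $H/(4K^3)$. Call a prime $p\le H^{1/5}$ with $p\nmid q$ *good* if, for all $I$ and $r$, the average of $F_I(g_j(n)\Gamma_j)$ over $I\cap(r+p\mathbb Z)$ is within $1/K$ of $\int F_I$. Otherwise call it *bad*. For good $p$ and all $I,r$,
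$$\sum_{n\in I,\ n\equiv r\ (p)}\psi(n)=\frac{|I|}p\Big(\int F_I+O(1/K)\Big).$$
Subtracting the mean over $r$ and summing over $I$ gives (4). It therefore suffices to show that there are at most $K^{O(1)}$ bad primes.

Let $p$ be bad. For some $j$ and some $|n_p|\le H$, Theorem C(ii) applies to $g_j(n_p+pqn)$ on an interval of length at least $H/(8K^3p)$. It gives a character $\xi$. There are only $K^{O(1)}$ pairs $(j,\xi)$. We show that two distinct bad primes $p,p'$ cannot give the same pair. Suppose that they do.

Call a real polynomial $\alpha$ *$p$-small* if, for each $l\ge1$, the coefficient of $n^l$ in $\alpha(n_p+pqn)$ is within $K^{O(1)}(p/H)^l$ of an integer. Let $s$ bound the degree of the filtration. Let $\alpha$ be $s!$ times a real polynomial of degree at most $s$ that lifts $\xi\circ g_j$. By Theorem C(ii), $\alpha$ is both $p$-small and $p'$-small.

Let $\beta n^i$, with $i\ge1$, be its leading term. Then $q^i\beta$ is within $K^{O(1)}H^{-i}$ of a fraction with denominator $p^i$, and also of a fraction with denominator $p'^i$. Distinct such fractions differ by at least $H^{-2i/5}$. So the two fractions coincide, and their common value is an integer. Thus
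$$\|q^i\beta\|_{\mathbb R/\mathbb Z}\le K^{O(1)}H^{-i}.$$
Since $|n_p|,|n_{p'}|\le H$, the binomial theorem shows that the monomial $q^i\beta n^i$ is itself $p$-small and $p'$-small. The same is therefore true of $q^i(\alpha-\beta n^i)$, which has lower degree.

Iterating, we find a positive integer $Q\le K^{O(1)}$ such that, for each $l\geq 1$, the coefficient of $n^l$ in $Q\alpha$ is within $K^{O(1)}H^{-l}$ of an integer. Hence $\exp(2\pi i\,Qs!\,\xi(g_j(n)))$ stays within $1/2$ of its initial value on an interval of length $H/K^{O(1)}$. But $\exp(2\pi i\,Qs!\,\xi)$ has integral zero and Lipschitz norm $K^{O(1)}$. For large $E$ this contradicts total equidistribution. $\square$

**Lemma 4.** *Fix a class $\Psi$ and an integer $s\ge2$, and put $H=sL$. Uniformly for $n_0\in[N]$, $1\le|q|\le B^{O(1)}$ and $\psi\in\Psi$,*
$$\mathbb E_{n\in[H]}\theta(n_0+qn)\psi(n)=o(1).$$

*Proof.* Expanding the square gives
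$$\tau(n)=\sum_{e\mid\Pi,\ e\le R^2}t_e1_{e\mid n},\qquad t_e=O(1),\qquad\sum_e\frac{t_e}e=1.$$
Therefore $\tau(n)-1=\sum_et_e(1_{e\mid n}-1/e)$. For $e=p_1\cdots p_r$ we telescope:
$$1_{e\mid n}-\frac1e=\sum_{j=1}^r\frac{1_{p_1\cdots p_{j-1}\mid n}}{p_{j+1}\cdots p_r}\Big(1_{p_j\mid n}-\frac1{p_j}\Big).$$
The expansion of $\rho$ has moduli at most $z^2$, with no prime factor above $z$, and coefficients at most $N^{o(1)}$. Multiply the two expansions and use $\sum_{e\mid\Pi}1/e=O(1)$. This gives
$$\theta(n)=\sum_{m\le R^4}\ \sum_{\substack{z<p\le R\\p\nmid m}}c_{m,p}\,1_{m\mid n}\Big(1_{p\mid n}-\frac1p\Big),\qquad|c_{m,p}|\le N^{o(1)}.$$

For each $m$, the set $\{n\in[H]:m\mid n_0+qn\}$ is empty or is a progression of step $m/(m,q)$. In the latter case its length $H_m$ satisfies $R^5\le H_m\le2|q|H/m$. Parametrize it by $[H_m]$. Then $\psi$ becomes another member of $\Psi$. Since $p>z>|q|$ and $p\nmid m$, the condition $p\mid n_0+qn$ becomes a single residue class mod $p$.

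Apply Lemma 3 with $T=z^{1/(2C)}$. There are at most $z^{1/2}$ exceptional primes, and for each of them the sum in (4) is trivially $O(H_m/z)$. Hence
$$\Big|\sum_{n\in[H]}\theta(n_0+qn)\psi(n)\Big|\le N^{o(1)}\sum_{m\le R^4}\frac{|q|H}m\Big(\frac{\log N}T+z^{-1/2}\Big)=o(H).\qquad\square$$

We now upgrade this linear estimate to a Gowers norm estimate. A *variable of scale $H$* is one that ranges uniformly over $\{W,2W,\dots,HW\}$.

**Proposition 5.** *Fix $s\ge2$ and a nonzero integer polynomial $a(\mathbf h)$, possibly constant, in variables of scale $B^3$. Let $v_l^0,v_l^1$ $(1\le l\le s)$ be variables of scale $L$. If $\eta\le4^{-s}/8$, then*
$$\mathbb E_{x,\mathbf h,\mathbf v}\prod_{\omega\in\{0,1\}^s}\theta\Big(x_1+a(\mathbf h)\sum_{l=1}^sv_l^{\omega_l}\Big)=o(1).$$

*Proof.* Put $H=sL$ and choose a prime $H'\in[20H,40H]$. For given $x$ and $\mathbf h$, let $q=Wa(\mathbf h)$. Define functions on $\mathbb Z_{H'}$ by
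$$f(n)=\theta(x_1+qn),\qquad\tilde\rho(n)=\rho(x_1+qn)\qquad(n\in[H]),$$
with $f=0$ and $\tilde\rho=1$ elsewhere.

The average over $\mathbf v$ equals
$$L^{-2s}\sum_{n_l^0,n_l^1\in[L]}\ \prod_\omega f\Big(\sum_l n_l^{\omega_l}\Big).$$
If one pair $(n_l^0,n_l^1)$ is fixed, the sum over the other pairs is a sum of squares. We may therefore enlarge the ranges to $\mathbb Z_{H'}$, one pair at a time. This shows that the average is nonnegative and is $O(\|f\|_{U^s[H]}^{2^s})$. So it suffices to prove
$$\mathbb E_{x,\mathbf h}\|f\|_{U^s[H]}^{2^s}=o(1). \tag{5}$$

Let $Z=\|\tilde\rho-1\|_{U^{2s}(\mathbb Z_{H'})}$. Since $H'>2H$, a cube in $\mathbb Z_{H'}$ with all vertices in $[H]$ is a cube $(n+\omega\cdot\mathbf m)_\omega$ in $\mathbb Z$. Expand $Z^{4^s}$ and translate $x_1$ by $qn$. By (2), the translation costs $N^{\varepsilon/2-1+o(1)}$. We obtain
$$\mathbb E_{x,\mathbf h}Z^{4^s}\ll\mathbb E_{\mathbf h}\,\mathbb E_{\mathbf m\in[-H,H]^{2s}}\Big|\mathbb E_x\prod_{\omega\in\{0,1\}^{2s}}(\rho-1)\big(x_1+a(\mathbf h)\,\omega\cdot W\mathbf m\big)\Big|+o(1).$$
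The $4^s$ polynomials here are distinct. Expanding the product and applying Lemma 2 gives $\mathbb EZ^{4^s}=o(1)$.

By (2), $|f|\le C_0\tilde\rho$ for some constant $C_0$. In particular $\|f\|_{U^s[H]}\ll1+Z$. Fix $\gamma\in(0,1]$, and take $\gamma'$ and $\Psi$ from Theorem B. We split the pairs $(x,\mathbf h)$ into three groups.

* Pairs with $Z>\gamma'$ contribute $O_{\gamma'}(\mathbb EZ^{4^s})=o(1)$ to (5).
* Pairs with $Z\le\gamma'$ and $q=0$ contribute $o(1)$, because $a(\mathbf h)=0$ has probability $o(1)$.
* For the remaining pairs, Lemma 4 and Theorem B, applied to $f/C_0$, give $\|f\|_{U^s[H]}\le C_0\gamma$ once $N$ is large.

Since $\gamma$ is arbitrary, (5) follows. $\square$

## 5. A weighted PET induction

We use Bergelson's PET induction with weights, as in [TZ1]. We record the weights separately in each coordinate, so that points sharing a coordinate share one weight. This is why general position is not needed.

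### Systems

All variables have scales between $B$ and $N$. A *form* is a fixed integer polynomial in the variables, with zero constant term, each of whose monomials is $o(N)$ throughout the ranges. Its values are multiples of $W$. A *system* consists of:

* a finite nonempty set $\mathcal S$ of *marked* forms;
* finite sets of forms $\mathcal Q_1,\dots,\mathcal Q_d$, with $\mathcal Q_1\cap\mathcal S=\varnothing$;
* a finite list $\mathcal F$ of $d$-tuples of forms, where each member $U$ carries a function $f_U:\mathbb Z^d\to\mathbb R$ that is $O(1)$ wherever it is evaluated.

For $\Phi=\rho-1$ or $\Phi=\theta$, the *average* of the system is
$$\Lambda=\mathbb E\ \prod_{S\in\mathcal S}\Phi(x_1+S)\prod_{U\in\mathcal F}f_U(x+U)\prod_{i=1}^d\prod_{Q\in\mathcal Q_i}\rho(x_i+Q),$$
taken over $x$ and all the variables.

Each argument below performs a finite sequence of algebraic operations that depends only on the initial forms. In particular it does not depend on $\eta$ or on the functions. We say that *$\eta$ is small* if Lemma 2, (3) and Proposition 5 apply to all the families that occur.

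The following two operations change $\Lambda$ by $o(1)$.

**Translation.** For a tuple of forms $V$, subtract $V$ from the members of $\mathcal F$, subtract $V_i$ from those of $\mathcal Q_i$, and subtract $V_1$ from those of $\mathcal S$. This amounts to translating $X$ by a vector of size $o(N)$. The symmetric difference lies in $2d$ boxes, independent of the variables, of volume $o(N^d)$ and with sides at least $N^{1/2}$. Their contribution is $o(1)$, by (3) and the bound $|\Phi|\ll\rho+1$.

**Shift.** Add to a variable of scale $H$ a multiple of $W$ that is $O(WH/B)$ and does not depend on that variable. By (2), the error is at most $B^{-1+o(1)}$.

### The Cauchy–Schwarz step

Distinguish a variable $y$, of scale $H_y$. From now on, degrees and leading terms refer to $y$. A system is *separated* if $S-U_1$ depends on $y$ for all $S\in\mathcal S$ and $U\in\mathcal F$.

A *pivot* is a tuple of forms $V$ such that $S-V_1$ depends on $y$ for every $S\in\mathcal S$. In a separated system, every member of $\mathcal F$ is a pivot.

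Let $h,h'$ be new variables of equal scale. Let $c$ be a nonzero integer polynomial in the old variables other than $y$, such that every monomial of $ch$ is $O(WH_y/B)$. The *step* with pivot $V$ and multiplier $c$ is the following operation.

1. Translate by $V$.
2. Discard the members of $\mathcal F$ that are free of $y$. Keep unchanged the members of each $\mathcal Q_i$ that are free of $y$.
3. Replace every other form or tuple $G(y)$ by its two children $G(y+ch)$ and $G(y+ch')$. The children of a tuple inherit its function.

**Lemma 6.** *A step takes a separated system to a separated system. For small $\eta$, the new average $\Lambda'$ satisfies $|\Lambda|^2\ll\Lambda'+o(1)$.*

*Proof.* The children of forms are forms, by the size condition on $ch$. Setting $h=h'=0$ recovers the parents. This shows that distinct forms have distinct descendants and that separation persists. The two children of a form depending on $y$ are also distinct. Thus no weight or marked form is repeated.

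After translation, write the integrand as $I\cdot F_0\cdot F_1(y)$. Here $I$ is the product of the $\rho$ factors free of $y$, and $F_0=O(1)$ is the product of the $f_U$ factors free of $y$. All the marked factors belong to $F_1$. Shifting $y$ by $ch$ and averaging over $h$ gives
$$\Lambda=\mathbb E\big[IF_0\,\mathbb E_hF_1(y+ch)\big]+o(1).$$
By (3), $\mathbb EI=1+o(1)$. So Cauchy–Schwarz gives
$$|\Lambda|^2\ll\mathbb E\big[I\,(\mathbb E_hF_1(y+ch))^2\big]+o(1)=\Lambda'+o(1).\qquad\square$$

Consider a finite list of polynomials, or of tuples, all depending on $y$. Its *type* is $(n_1,n_2,\dots)$, where $n_j$ is the number of distinct leading coefficients among the members of degree $j$. We compare two types at the largest index where they differ. This is a well-ordering. We will use the following fact.

> $(*)$ If a member of least degree is subtracted from all members, and the results free of $y$ are discarded, then the type decreases.

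Indeed, if that degree is $j$, then $n_j$ drops by one and the higher entries are unchanged. Note also that passing to children preserves leading terms.

**Lemma 7.** *In a separated system, let $\mathcal F_0$ be a sublist of $\mathcal F$. Finitely many steps, with pivots among the descendants of $\mathcal F_0$, remove all descendants of $\mathcal F_0$. Any admissible multipliers may be used.*

*Proof.* After one step, all surviving descendants depend on $y$. From then on, choose a descendant of least degree as the pivot. By $(*)$, the type of the list of descendants decreases at each step. $\square$

### Two deletion estimates

**Proposition 8.** *Suppose that all variables have scale at least $B^3$, that $\mathcal S=\{S\}$, and that $U_1\ne S$ for all $U\in\mathcal F$. If $\Phi=\rho-1$ and $\eta$ is small, then $\Lambda=o(1)$.*

*Proof.* Call the variables $\mathbf u$. Each $S-U_1$ is nonzero with zero constant term, so it is nonconstant. Choose a fixed integer vector $\mathbf c$ at which none of the top homogeneous parts of these polynomials vanishes.

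Introduce a new variable $y$ of scale $B^2$, and shift $\mathbf u$ to $\mathbf u+y\mathbf c$. The resulting system is separated. Remove all of $\mathcal F$ by Lemma 7, using multiplier $1$ and new variables of scale $B$.

In the final average, expand the factors $\rho-1$. By (3), each term is $\pm(1+o(1))$, and the signs sum to zero. Lemma 6 completes the proof. $\square$

By symmetry, Proposition 8 and the next proposition also hold with any other coordinate in place of the first.

**Proposition 9.** *Suppose that the only variable is $y$, of scale $Y$, that $\mathcal S=\{S\}$, and that $U_1\ne S$ for all $U\in\mathcal F$. If $\Phi=\theta$ and $\eta$ is small, then $\Lambda=o(1)$.*

*Proof.* The system is separated. By Lemma 6, it suffices to transform it by steps into a system with average $o(1)$.

Since $\theta=\rho(\tau-1)$, we may also *unmark* a form $S'$ without changing the average. To do so, move $S'$ from $\mathcal S$ to $\mathcal Q_1$, and add $(S',0,\dots,0)$ to $\mathcal F$ with the bounded function $x\mapsto\tau(x_1)-1$.

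**Stage 1: linearizing the first coordinate.** In this stage every multiplier is $1$ and every new variable has scale $B^3$. We keep exactly one marked form $S$. Put
$$\mathcal G=\{S\}\cup\{U_1:U\in\mathcal F\}.$$

Given $T\in\mathcal G$ with $\deg(S-T)\ge2$, define a *round* as follows. Let $\mathcal F_0$ consist of those $U$ for which $U_1-T$ is free of $y$. Remove $\mathcal F_0$ by Lemma 7, and after each step unmark one of the two children of $S$.

The first pivot in a round has first coordinate $T$, up to a term free of $y$. All later pivots have first coordinate free of $y$. Hence, after the first translation, the marked form always has the leading term of the original $S-T$, which has degree at least two. The difference of its two children therefore depends on $y$, so unmarking preserves separation.

At the end of the round, every member of the new $\mathcal G$ depends on $y$. Its leading terms are exactly those of the polynomials $G-T$ that depend on $y$, with $G$ in the old $\mathcal G$.

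We perform rounds as long as $m=\max_{G\in\mathcal G}\deg(S-G)$ is at least $2$. In the first round, choose $T$ attaining this maximum. Afterwards $S$ has maximal degree in $\mathcal G$. We maintain this property in later rounds by choosing $T$ as follows.

* If all members of $\mathcal G$ have the same leading term, again choose $T$ with $\deg(S-T)=m$. The maximal degree drops to $m$ and is attained by the new $S$.
* Otherwise, choose $T$ of least degree among the members whose leading term differs from that of $S$. Then $T$ has least degree in all of $\mathcal G$, and $\deg(S-T)=\deg S\ge m\ge2$. The new $S$ still has maximal degree, and $(*)$ applies.

In both cases the type of $\mathcal G$ decreases. So the process terminates, and then $\deg(S-U_1)=1$ for all $U\in\mathcal F$. Let $\mathbf h$ denote the variables introduced so far.

**Stage 2: producing a cube.** Translate by $(S,0,\dots,0)$. Now $S$ and all the $U_1$ have degree at most one. Let $a_U(\mathbf h)\ne0$ be the coefficient of $y$ in $S-U_1$. Put $a=\prod_Ua_U$, where an empty product is $1$.

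Remove all of $\mathcal F$ by Lemma 7, this time without unmarking. Use new variables of scale $L$. When the pivot descends from $U$, use the multiplier $a/a_U$. This is admissible because $B^{O(1)}L\le Y/B$.

A translation changes the coefficient of $y$ by the same amount in every marked form and every first coordinate of a tuple. Passing to children does not change these coefficients. So if the pivot $V$ descends from $U$, every marked form minus $V_1$ has $y$-coefficient $a_U$. Its children are therefore obtained by adding $av^0$ or $av^1$, where $v^0,v^1$ are the new variables. By induction, after $s$ steps,
$$\mathcal S=\Big\{S_0+a(\mathbf h)\sum_{l=1}^sv_l^{\omega_l}:\ \omega\in\{0,1\}^s\Big\} \tag{6}$$
for some form $S_0$.

Once $\mathcal F$ is empty, perform two more steps, each with the current $(S_0-y,0,\dots,0)$ as pivot and with multiplier $a$. This preserves (6) and ensures $s\ge2$.

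**Stage 3: deleting the remaining weights.** The integrand now consists of the factors $\theta(x_1+S)$, with $S$ as in (6), and of weights $\rho(x_i+Q)$. All scales are at least $B^3$.

We replace these weights by $1$, one at a time. Each replacement has error $o(1)$, by Proposition 8 in coordinate $i$ with marked form $Q$. To check its hypotheses, write each $\theta(x_1+S)$ as $\rho(x_1+S)f_U(x+U)$, where $f_U(x)=\tau(x_1)-1$, $U_1=S$ and $U_i\ne Q$. For $i=1$ the last condition holds because $\mathcal S\cap\mathcal Q_1=\varnothing$. For $i\ne1$ we are free to choose $U_i$.

Finally, translate away $S_0$. What remains is $o(1)$ by Proposition 5. $\square$

## 6. Proof of Theorem 1

Let $\mathcal V\cong\mathbb Z^D$ be the group of integer polynomials in $y$ of degree at most $D$ with zero constant term. Let $y$ have scale $Y$. Since $y\le N^{1/D}/W$, every element of $\mathcal V$ is a form.

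For a finite set $\Omega\subset\mathcal V$, define
$$\mathsf w(x,y)=\prod_{i=1}^d\prod_{Q\in\Omega}\nu(x_i+Q(y)).$$
For $\mathcal E\subseteq\Omega^d$, let $\pi_i\mathcal E$ be its $i$-th projection, and put $\kappa(\mathcal E)=\sum_i|\pi_i\mathcal E|$. The next statement is a polynomial analogue of the compatibility property in [TZ3].

**Proposition 10.** *Let $\eta$ be small in terms of $\Omega$ and $d$. Suppose that all coordinates of all points of $A$ are primes exceeding $R$. Then, for every $\mathcal E\subseteq\Omega^d$,*
$$\mathbb E_{x,y}\,\mathsf w(x,y)\prod_{U\in\mathcal E}1_A(x+U(y))=\Theta^{\kappa(\mathcal E)}\,\mathbb E_{x,y}\prod_{U\in\mathcal E}1_A(x+U(y))+o(1).$$

*Proof.* We delete the factors $\nu(x_i+S)$ with $S\notin\pi_i\mathcal E$, one at a time. By symmetry, consider $i=1$. The error made is the same average with that factor replaced by
$$(\nu-1)(x_1+S)=(\rho-1)(x_1+S)+\theta(x_1+S).$$
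Write each other remaining weight $\nu(x_{i'}+Q)$ as $\rho(x_{i'}+Q)f_U(x+U)$, where $f_U(x)=\tau(x_{i'})$, $U_{i'}=Q$ and $U_1\ne S$. The tuples in $\mathcal E$ also have first coordinate different from $S$. So the two error terms are $o(1)$, by Propositions 8 and 9.

After these deletions, $\kappa(\mathcal E)$ weights remain. Each equals $\Theta$ wherever the product of the indicators is nonzero. $\square$

Suppose that Theorem 1 fails for some $P_1,\dots,P_k$, $\delta$ and $\varepsilon$. Then there are admissible $A$ and $M$, along a sequence $N\to\infty$, for which the number of configurations is $c_NN^dM/(\log N)^\kappa$ with $c_N\to0$. Choose $w\to\infty$ so slowly that $w\le\log\log\log N$ and
$$W^{d+2}c_N\to0. \tag{7}$$

**Choice of parameters.** Discard the points of $A$ having a coordinate at most $R$. Then restrict $A$ to its most popular class $b$ mod $W$. By Chebyshev's bound, the resulting set, still called $A$, satisfies
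$$A\subseteq X,\qquad|A|\gg_d\delta\Big(\frac N{\varphi(W)\log N}\Big)^d.$$
By (1), there is $\delta'>0$, depending only on $d,\delta,\varepsilon$ and **not on $\eta$**, such that
$$\Theta^d|A|/|X|\ge3\delta' \tag{8}$$
for all large $N$.

The map sending $t\in\mathbb Z$ to the polynomial tuple $P_j(ty)\in\mathcal V^d\cong\mathbb Z^{dD}$ is polynomial in $t$ and vanishes at $t=0$. Apply Theorem A to these $k$ maps and to $\delta'$, obtaining $J$. Put
$$\Omega=\{a_1y+\dots+a_Dy^D:\ a_1,\dots,a_D\in[J]\}.$$
Then every subset of $\Omega^d$ of density at least $\delta'$ contains a set
$$\mathcal E_{U,t}=\{U(y)+P_j(ty):1\le j\le k\},\qquad U\in\Omega^d,\ t\in[J].$$
Each such set has $\kappa(\mathcal E_{U,t})=\kappa$. Only now do we fix $\eta$, small enough for Proposition 10 with this $\Omega$.

**Sampling.** Following [FZ], define
$$E_{x,y}=\{U\in\Omega^d:x+U(y)\in A\}.$$
Proposition 10 with $\mathcal E=\varnothing$ gives $\mathbb E\,\mathsf w=1+o(1)$. With $\mathcal E=\{U\}$ it gives
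$$\mathbb E\,\mathsf w\,1_A(x+U(y))=\Theta^d\,\mathbb E\,1_A(x+U(y))+o(1)=\Theta^d|A|/|X|+o(1).$$
The last equality is a translation as in Section 5, which is valid because $\Theta^d1_A(x)\ll\prod_i\rho(x_i)$. Averaging over $U$ and using (8), we get
$$\mathbb E\,\mathsf w\,\frac{|E_{x,y}|}{|\Omega|^d}\ge3\delta'-o(1).$$
The pairs $(x,y)$ with $|E_{x,y}|<\delta'|\Omega|^d$ contribute at most $\delta'+o(1)$ to the left side. Hence, for large $N$,
$$\mathbb E\,\mathsf w\,1_{\{|E_{x,y}|\ge\delta'|\Omega|^d\}}\ge\delta'.$$
By the choice of $J$ and the pigeonhole principle, there is a pair $(U,t)$ with $\mathcal E_{U,t}\subseteq\Omega^d$ and
$$\mathbb E\,\mathsf w\prod_{j=1}^k1_A\big(x+U(y)+P_j(ty)\big)\ge\delta'J^{-dD-1}.$$

Apply Proposition 10 to $\mathcal E_{U,t}$. Since $\Theta\ll\log N$, the number of pairs $(x,y)$ for which all $k$ of these points lie in $A$ is
$$\gg\Theta^{-\kappa}|X|\,Y\gg\frac{N^dM}{W^{d+2}(\log N)^\kappa}.$$
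The map $(x,y)\mapsto(x+U(y),ty)$ is injective, and $1\le ty\le JM/W\le M$ for large $N$. So these pairs give distinct configurations counted in Theorem 1. Therefore $c_N\gg W^{-d-2}$, which contradicts (7). $\blacksquare$

## References

[BL] V. Bergelson, A. Leibman, *Polynomial extensions of van der Waerden's and Szemerédi's theorems*, J. Amer. Math. Soc. 9 (1996), 725–753.

[CMT] B. Cook, Á. Magyar, T. Titichetrakun, *A multidimensional Szemerédi theorem in the primes*, arXiv:1306.3025.

[DK] P. Dodos, V. Kanellopoulos, *Uniformity norms, their weaker versions, and applications*, arXiv, October 2016.

[FZ] J. Fox, Y. Zhao, *A short proof of the multidimensional Szemerédi theorem in the primes*, arXiv:1307.4679.

[GT1] B. Green, T. Tao, *The primes contain arbitrarily long arithmetic progressions*, Ann. of Math. 167 (2008), 481–547.

[GT2] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012), 465–540.

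[GT3] B. Green, T. Tao, *The Möbius function is strongly orthogonal to nilsequences*, Ann. of Math. 175 (2012), 541–566.

[GTZ] B. Green, T. Tao, T. Ziegler, *An inverse theorem for the Gowers $U^{s+1}[N]$-norm*, Ann. of Math. 176 (2012), 1231–1372.

[LMPP] A. Lott, Á. Magyar, G. Petridis, J. Pintz, *Polynomial configurations in dense subsets of the prime lattice*, arXiv:2504.14424.

[Mat] L. Matthiesen, *Correlations of the divisor function*, arXiv:1011.0019.

[MTW] L. Matthiesen, J. Teräväinen, M. Wang, *Quantitative asymptotics for polynomial patterns in the primes*, arXiv:2405.12190.

[TZ1] T. Tao, T. Ziegler, *The primes contain arbitrarily long polynomial progressions*, Acta Math. 201 (2008), 213–305.

[TZ2] T. Tao, T. Ziegler, *Narrow progressions in the primes*, in Analytic Number Theory, Springer, 2015.

[TZ3] T. Tao, T. Ziegler, *A multi-dimensional Szemerédi theorem for the primes via a correspondence principle*, arXiv:1306.2886.
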